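# Airy fluctuations of the arctic curve in the six-vertex model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the extreme paths of the six-vertex model with domain wall boundary conditions converge to the Airy line ensemble at every point of the open arctic arcs, for all weights with $c\ge\max(a,b)$. This range contains the whole antiferroelectric phase, the part $\Delta\le0$ of the disordered phase, and the uniform measure on alternating sign matrices. For these weights we obtain the arctic curve conjectured by Colomo, Pronko and Zinn-Justin, together with its GUE Tracy–Widom fluctuations. The proof rests on a sharp estimate for the effect of adding one path, obtained by comparing the Izergin–Korepin determinant with a Cauchy determinant.

## 1. Introduction

The partition functions of the stochastic colored six-vertex model obey hidden symmetries, such as the shift-invariance of [BGW] and the flip-invariance of Galashin [Gal]. These are identities of rational functions, so they hold for all values of the parameter $q$. The limit theorems that connect the model to the Kardar–Parisi–Zhang (KPZ) class [BCG, ACH] are more restrictive, because they need the weights to be transition probabilities.

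The same partition functions define probability measures outside this range. Take the $N\times N$ domain of [Gal] with constant rapidities, and require that no path join its left and right sides. Up to an elementary factor, the probability of this event is the partition function of the six-vertex model with *domain wall boundary conditions* and anisotropy $\Delta=(q^{1/2}+q^{-1/2})/2$. Stochastic weights have $\Delta>1$. For $\Delta<1$ the model is no longer a Markov process. It develops frozen corners, and their boundary, the *arctic curve*, has long been expected to show KPZ fluctuations. We prove this for a two-parameter family of weights.

### 1.1. The model

Fix $a,b,c>0$. Label the vertices of an $N\times N$ grid by $(k,l)$, where $k$ is the column counted from the right and $l$ is the row counted from the bottom. A *configuration* is a family of up-right paths $\Gamma_1,\dots,\Gamma_N$, where $\Gamma_j$ enters from the left in row $j$ and exits through the top in column $j$. Paths may touch at a vertex, but they may not cross or share an edge.

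A vertex has weight $a$ if it is visited by no path or by two paths. It has weight $b$ if one path goes straight through it, and weight $c$ if one path turns there. The probability of a configuration is the product of its vertex weights divided by the partition function $Z_N$. The anisotropy is $\Delta=(a^2+b^2-c^2)/(2ab)$. All vertices between $\Gamma_1$ and the bottom right corner are empty.

Throughout, we assume that
$$c\ge\max(a,b).\tag{1.1}$$
After multiplying the weights by a constant, we may write
$$a=[A],\qquad b=[B],\qquad c=[G],\qquad A,B>0,\quad G:=A+B.$$
Here $[\xi]$ denotes $\sin\xi$, $\xi$ or $\sinh\xi$ according as $c<a+b$, $c=a+b$ or $c>a+b$. In the first case $A,B,\pi-G$ are the angles of a triangle with sides $a,b,c$, so (1.1) gives $\pi-G\ge A$.

### 1.2. The arctic curve

If $c\le a+b$, let $\vartheta(\xi):=\sin(\pi\xi/G)$ and $\vartheta_*(\xi):=1$. If $c>a+b$, let $\vartheta(\xi):=\theta_1(\pi\xi/G)$ and $\vartheta_*(\xi):=\theta_4(\pi\xi/G)$ be the Jacobi theta functions with nome $e^{-\pi^2/G}$. Set
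$$g(\xi):=\frac{c}{[\xi][G-\xi]},\qquad r(\xi):=\frac{\vartheta(\xi)}{\vartheta(A-\xi)},\qquad F(\xi):=\log\frac{[A-\xi]\,r(\xi)}{[\xi]},$$
and write $g_1(\xi):=g(A-\xi)$, $g_2(\xi):=g(\xi)$.

**Lemma 1.1.** *For each $\xi_0\in(0,A)$ there is a unique pair $(k_0,l_0)$ such that*
$$R:=-F'-k_0g_1-l_0g_2$$
*satisfies $R(\xi_0)=R'(\xi_0)=0$. Moreover, $0<k_0,l_0<1$, and at $\xi_0$ we have*
$$R''<0,\qquad D:=\frac{g_1'g_2-g_1g_2'}{2(g_1+g_2)}>0.$$

As $\xi_0$ varies, $(k_0,l_0)$ traces the *arctic arc*. This is the curve predicted in [CP10, CPZ].

### 1.3. Main result

Fix $\xi_0\in(0,A)$ and put $\varepsilon:=(2/(N|R''(\xi_0)|))^{1/3}$. To a point $(k,l)=N(k_0,l_0)+(\delta k,\delta l)$ we assign the coordinates
$$x:=D\varepsilon^2(\delta l-\delta k),\qquad h:=-\varepsilon\,\big(g_1(\xi_0)\,\delta k+g_2(\xi_0)\,\delta l\big).\tag{1.2}$$
In these coordinates $\Gamma_j$ is the graph of a piecewise linear function $h=\mathcal L^N_j(x)$, and $\mathcal L^N_1\ge\mathcal L^N_2\ge\cdots$.

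Let $\mathcal A=(\mathcal A_j)_{j\ge1}$ be the parabolic Airy line ensemble [PS, CH14]. We normalize it so that $\mathcal A_1(x)+x^2$ is the Airy$_2$ process. In particular, $\mathcal A_1(0)$ has the GUE Tracy–Widom distribution [TW].

**Theorem 1.2.** *Assume (1.1) and let $\xi_0\in(0,A)$. As $N\to\infty$, the ensemble $(\mathcal L^N_j)_{j\ge1}$ converges in distribution to $\mathcal A$, uniformly on compact subsets of $\mathbb Z_{\ge1}\times\mathbb R$.*

**Remark 1.3.** The symmetries of the square permute the four corners, possibly exchanging $a$ and $b$. Since (1.1) is symmetric in $a$ and $b$, the theorem covers all four arcs.

### 1.4. Applications

**Corollary 1.4.** *Assume (1.1). After scaling by $1/N$, the empty region between $\Gamma_1$ and the bottom right corner converges in probability to the region cut off by the arctic arc.*

For $a=b=c$ the configurations are equally likely. They are in bijection with alternating sign matrices, whose nonzero entries are the vertices where a single path turns.

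**Corollary 1.5.** *Let $m_N$ be the size of the largest square block of zeros in a given corner of a uniformly random $N\times N$ alternating sign matrix. Then*
$$2^{4/3}\,3^{1/6}\,N^{-1/3}\Big(\big(1-\tfrac{\sqrt3}2\big)N-m_N\Big)$$
*converges in distribution to the GUE Tracy–Widom law.*

### 1.5. Related work

At $\Delta=0$ the model is equivalent to domino tilings of the Aztec diamond. There the arctic curve was found in [JPS], and the Airy process by Johansson [Joh]. Aggarwal [Agg] established the arctic curve for $a=b=c$. To our knowledge, the curve had not been proved for other weights in the range (1.1), and Airy fluctuations had not been proved for any $\Delta\ne0$ in this range. Colomo and Pronko [CP24] derived the statement of Corollary 1.5 from a conjectural determinant formula. Ayyer, Chhita and Johansson [ACJ] proved GOE fluctuations for the maximum of the top path of an alternating sign matrix, which is a different observable.

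Several ingredients of our proof come from earlier work.

- Probing the arctic curve with one extra path is the *tangent method* of Colomo and Sportiello [CS], made rigorous for $a=b=c$ in [Agg]. We carry it out at the scale $N^{1/3}$. The resulting formula, Proposition 3.2(ii), is a counterpart of an identity of Rains [Rai] and Emrah–Janjigian–Seppäläinen [EJS] for last passage percolation.
- The link between the Izergin–Korepin determinant and orthogonal polynomials is due to Zinn-Justin [ZJ]. It was analyzed by Riemann–Hilbert methods in [BF, BL], and with finitely many inhomogeneities in [GL]. We use a softer comparison argument that treats all phases together.
- The tightness proof follows the resampling method of Corwin and Hammond [CH14, CH16]. The limit is identified using the characterization theorem of Aggarwal and Huang [AH].

### 1.6. Outline

In Section 2 we prove Lemma 1.1 and estimate the effect of adding a row and a column to the grid. In Section 3 we turn this estimate into a statement about $\Gamma_1$. Section 4 proves tightness and the Brownian Gibbs property. Theorem 1.2 and its corollaries are proved in Section 5.

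## 2. The Izergin–Korepin determinant

### 2.1. Integral representations

Let $\mu$ be Lebesgue measure on $\mathbb R$ if $c\le a+b$, and twice the counting measure on $2\mathbb Z$ if $c>a+b$. Set
$$n(s):=\begin{cases}\dfrac{1-e^{-(\pi-G)s}}{1-e^{-\pi s}},&c<a+b,\\[2mm] \min(1,e^{Gs}),&c\ge a+b,\end{cases}\qquad n_0(s):=\frac1{1+e^{-Gs}},\qquad \chi(s):=\frac{e^{As}-1}{e^{Gs}-1}.$$
Both $n$ and $n_0$ are positive and continuous, and both satisfy $n(-s)=e^{-Gs}n(s)$. Since $G>A$, and $\pi-G\ge A$ when $c<a+b$, we have
$$n(s)/n_0(s)=1+O(e^{-A|s|}).\tag{2.1}$$
In particular, $n/n_0$ is bounded above and away from zero.

**Lemma 2.1.** *For $0<\xi<G$,*
$$g(\xi)=\int e^{-\xi s}\,n\,d\mu,\qquad g_0(\xi):=\frac{\vartheta'(0)\,\vartheta_*(\xi)}{\vartheta_*(0)\,\vartheta(\xi)}=\int e^{-\xi s}\,n_0\,d\mu.$$
*For $0<\xi<A$,*
$$-F'(\xi)=\int e^{-\xi s}\chi\, n\,d\mu,\qquad r'(\xi)>0.$$

*Proof.* Let $\psi(\xi)$ be the logarithmic derivative of $[\xi]/\vartheta(\xi)$. Then $-F'(\xi)=\psi(\xi)+\psi(A-\xi)$.

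Suppose first that $c<a+b$. Then $g(\xi)=\cot\xi-\cot(\xi+\pi-G)$ and $\psi(\xi)=\cot\xi-\frac\pi G\cot\frac{\pi\xi}G$. The identity
$$\frac\pi L\cot\frac{\pi\xi}L=\mathrm{p.v.}\int\frac{e^{-\xi s}\,ds}{1-e^{-Ls}}\qquad(0<\xi<L)$$
gives the formula for $g$. It also gives $\psi(\xi)=-\,\mathrm{p.v.}\int e^{-\xi s}n(s)(e^{Gs}-1)^{-1}ds$. Substituting $s\mapsto-s$ in the integral for $\psi(A-\xi)$ yields the formula for $F'$. The formula for $g_0$ is Euler's beta integral. The case $c=a+b$ follows by multiplying $A,B,\xi$ by a factor that tends to $0$.

Now let $c>a+b$. The formula for $g$ is the geometric series expansion of $\coth\xi+\coth(G-\xi)$. The formula for $g_0$ is the Fourier series of the Jacobi function $\mathrm{dn}$, combined with Jacobi's imaginary transformation. The same transformation gives
$$\vartheta(\xi)=\text{const}\cdot e^{-\xi^2/G}\sinh\xi\prod_{m\ge1}(1-e^{2\xi-2mG})(1-e^{-2\xi-2mG}).\tag{2.2}$$
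Hence
$$\psi(\xi)=\frac{2\xi}G+2\sum_{m\ge1}\frac{e^{2m\xi}-e^{-2m\xi}}{e^{2mG}-1}.$$
Adding $\psi(A-\xi)$ gives the formula for $F'$ term by term.

In all cases $\log\vartheta$ is strictly concave on $(0,G)$ (see (2.2) for $c>a+b$) and symmetric about $G/2$. Therefore
$$(\log r)'(\xi)>(\log\vartheta)'(\xi)+(\log\vartheta)'(G-\xi)=0.\qquad∎$$

### 2.2. Proof of Lemma 1.1

Put $y:=e^{-Bs}$ and $p:=G/B>1$, so that $\chi=(y-y^p)/(1-y^p)$. For any $k,l$, the function $(1-y^p)(\chi-ky-l)$ is a nonzero linear combination of $1,y,y^p,y^{p+1}$. By Descartes' rule of signs it has at most three positive zeros, counted with multiplicity. One of them comes from the factor $1-y^p$, so $\chi-ky-l$ has at most two. Thus $d^2\chi/dy^2$ never vanishes. Since $\chi$ goes from $0$ to $1$ as $y$ goes from $0$ to $\infty$, it is strictly concave and increasing in $y$. Its slope at $y=0$ is $1$.

Let $\nu$ be the measure $e^{-\xi_0s}n\,d\mu$. We have $g_1(\xi)=g(B+\xi)$, so $g_1/g_2$ at $\xi_0$ is the normalized $\nu$-mean of $y$. Its derivative is the covariance of $y$ and $-s$, which is positive. This gives $D>0$ and shows that $(k_0,l_0)$ exists and is unique.

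By Lemma 2.1, $f:=\chi-k_0y-l_0$ is orthogonal to $1$ and $s$ with respect to $\nu$. Hence $f$ changes sign at two points $s_1<s_2$. So $k_0y+l_0$ is a chord of $\chi$, which gives $0<k_0,l_0<1$. Finally, $f$ is positive between $s_1$ and $s_2$ and negative outside, so
$$R''(\xi_0)=\int(s-s_1)(s-s_2)f\,d\nu<0.\qquad∎$$

### 2.3. Adding a row and a column

Write $a_\xi:=[A-\xi]$, $b_\xi:=[B+\xi]$ and $\varphi(\xi):=c/(a_\xi b_\xi)$. Suppose that the vertex in row $i$ and column $j$ has weights $a_{\lambda_i+\nu_j}$, $b_{\lambda_i+\nu_j}$, $c$. The Izergin–Korepin formula [Kor, Ize] states that the partition function is
$$\frac{\prod_{i,j}a_{\lambda_i+\nu_j}b_{\lambda_i+\nu_j}}{\prod_{i<j}[\lambda_i-\lambda_j][\nu_i-\nu_j]}\,\det\big(\varphi(\lambda_i+\nu_j)\big)_{i,j}.\tag{2.3}$$

We add to our grid a row $l=0$ with rapidity $\xi$ and a column $k=0$ with rapidity $\xi'$. All other rapidities are $0$. Let $Z_{N+1}(\xi,\xi')$ be the resulting partition function, and set
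$$\Omega_N(\xi,\xi'):=\frac{Z_{N+1}(\xi,\xi')}{c\,Z_N\,b_\xi^N\,b_{\xi'}^N}.$$

**Proposition 2.2.** *Uniformly in $N$ and in $\xi,\xi'$ from a compact subset of $(0,A)$,*
$$\Omega_N(\xi,\xi')=e^{N(F(\xi)+F(\xi'))}\big(1+O(|\xi+\xi'-A|)\big).$$

Let $w:=e^{-As}n\,\mu$, so that $\varphi(\xi)=\int e^{\xi s}dw$. Let $p_0,p_1,\dots$ be the orthonormal polynomials of $w$, and put
$$\hat p_m(\xi):=\int p_m(s)e^{\xi s}\,dw,\qquad K_N(\xi,\xi'):=\varphi(\xi+\xi')-\sum_{m<N}\hat p_m(\xi)\hat p_m(\xi').$$
When the first $N$ row and column rapidities tend to $0$, the ratio of the determinants of sizes $N+1$ and $N$ in (2.3) tends to the Schur complement $K_N(\xi,\xi')$. Therefore
$$\Omega_N=e^{N(F(\xi)+F(\xi'))}\,\Psi_N,\qquad \Psi_N:=\frac{K_N(\xi,\xi')}{\varphi(\xi+\xi')\,(r(\xi)r(\xi'))^N}.\tag{2.4}$$

Let $U$ be a thin open rectangle in $\mathbb C$ around a compact subinterval of $(0,A)$, symmetric about $A/2$. By Lemma 2.1, we may assume that the derivative of $\log|r|$ in $\operatorname{Re}\xi$ is bounded below on $U$ by a positive constant. Note that $|r|=1$ on the line $\operatorname{Re}\xi=A/2$. We shrink $U$ below without comment.

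**Lemma 2.3.** *We have $|\hat p_m(\xi)|\le C|r(\xi)|^m$ for all $m\ge0$ and $\xi\in U$.*

*Proof.* Define $\varphi^0$, $\hat p^{\,0}_m$ and $K^0_m$ in the same way for the measure $w_0:=e^{-As}n_0\,\mu$. Thus $\varphi^0(\xi)=g_0(A-\xi)$. The determinant formula of Cauchy (for $c\le a+b$) and Frobenius [Fro] (for $c>a+b$) reads
$$\det\big(g_0(x_i+y_j)\big)_{i,j=1}^m=\vartheta'(0)^m\,\frac{\vartheta_*\big(\sum_i(x_i+y_i)\big)}{\vartheta_*(0)}\,\frac{\prod_{i<j}\vartheta(x_i-x_j)\vartheta(y_i-y_j)}{\prod_{i,j}\vartheta(x_i+y_j)}.$$
Taking the ratio of sizes $m+1$ and $m$ as above, we obtain
$$K^0_m(\xi,\xi')=\vartheta'(0)\,\frac{\vartheta_*((m+1)A-\xi-\xi')}{\vartheta_*(mA)}\,\frac{(r(\xi)r(\xi'))^m}{\vartheta(A-\xi-\xi')}.$$
On the real line, $\vartheta_*$ is positive and periodic. Writing $d(\xi):=|\operatorname{Re}\xi-A/2|$, we get
$$|K^0_m(\xi,\bar\xi)|\le C|r(\xi)|^{2m}/d(\xi).\tag{2.5}$$

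Suppose that $\operatorname{Re}\xi<A/2$. Since $p_m$ is orthogonal to polynomials of lower degree, $|\hat p_m(\xi)|$ is at most the $L^2(w)$-distance from $e^{\xi s}$ to these polynomials. As $w\le Cw_0$, this gives $|\hat p_m(\xi)|^2\le CK^0_m(\xi,\bar\xi)$.

Suppose that $\operatorname{Re}\xi>A/2$. We write
$$\hat p_m(\xi)=\int p_me^{\xi s}\,dw_0+\int p_me^{\xi s}\Big(\frac n{n_0}-1\Big)dw_0,$$
and note that $p_m$ has bounded norm in $L^2(w_0)$. The second integral is $O(1)$ by (2.1), because $0<\operatorname{Re}\xi<A$. For the first, expand $p_m$ in the orthonormal polynomials of $w_0$. The squared modulus of the integral is then at most
$$C\sum_{j\le m}|\hat p^{\,0}_j(\xi)|^2=C\big(\varphi^0(\xi+\bar\xi)-K^0_{m+1}(\xi,\bar\xi)\big),$$
where the right side is understood by analytic continuation. By (2.5), this is at most $C|r(\xi)|^{2m}/d(\xi)$, since $|r(\xi)|\ge1$.

In both cases the analytic function $\hat p_m/r^m$ is bounded by $Cd(\xi)^{-1/2}$. This bound is locally integrable in the plane, so the mean value property over discs gives a uniform bound. ∎

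*Proof of Proposition 2.2.* The function $1/\varphi$ is entire, so $\Psi_N$ is analytic on $U\times U$. If $\xi+\xi'=A$, then $1/\varphi(\xi+\xi')=0$ and $r(\xi)r(\xi')=1$, so $\Psi_N=1$. By Cauchy's estimate, it suffices to bound $\Psi_N$ uniformly on $U\times U$.

Put $\rho:=|r(\xi)r(\xi')|$. If $\rho>1$, Lemma 2.3 and the definition of $K_N$ give $|\Psi_N|\le C/(\rho-1)$. If $\rho<1$, we claim that
$$K_N(\xi,\xi')=\sum_{m\ge N}\hat p_m(\xi)\hat p_m(\xi').$$
When both real parts are less than $A/2$, this is Parseval's identity. (Polynomials are dense in $L^2(w)$ because $w$ has exponential tails.) Any other point with $\rho<1$ can be joined to this region within $\{\rho<1\}$ by decreasing the real parts. The series converges locally uniformly there by Lemma 2.3, so the claim follows by analytic continuation. Hence $|\Psi_N|\le C/(1-\rho)$.

We have shown that $\log|\Psi_N|\le C-\log|1-\rho|$. The left side is subharmonic in $\xi'$. The averages of the right side over discs of a fixed radius in $\xi'$ are bounded, uniformly in $\xi$. So $\Psi_N$ is uniformly bounded. ∎

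## 3. Adding a path

From now on we view a path as the graph of its *height* $-(k+l)$ as a function of its *time* $l-k$. The words "above" and "below" refer to this picture, so $\Gamma_1$ is the top path.

For steps $e,e'\in\{\mathsf R,\mathsf U\}$ (right and up), put $v(e,e'):=b/a$ if $e=e'$ and $v(e,e'):=c/a$ otherwise. Let $\mathrm{wt}(\gamma)$ be the product of $v$ over the pairs of consecutive steps of $\gamma$. The weight of a configuration is then
$$a^{N^2}\,\omega^{\#\{\text{vertices visited twice}\}}\prod_j\mathrm{wt}(\Gamma_j),\qquad \omega:=(a/c)^2\le1.\tag{3.1}$$

### 3.1. A measure on bi-infinite paths

For $\zeta\in(0,A)$, let $X_\zeta:=a_\zeta/b_\zeta$. This is a decreasing function with $(\log X_\zeta)'=-g_1(\zeta)$. The addition formulas give
$$1-\frac baX_\zeta=\frac{c[\zeta]}{ab_\zeta},\qquad a_\xi a_{\xi'}-[\xi][\xi']=a\,a_{\xi+\xi'},$$
and hence
$$\Big(1-\frac baX_\xi\Big)\Big(1-\frac baX_{\xi'}\Big)-\frac{c^2}{a^2}X_\xi X_{\xi'}=-\frac{c^2\,a_{\xi+\xi'}}{a\,b_\xi b_{\xi'}}.\tag{3.2}$$

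Put $\sigma_\zeta(\mathsf R):=X_\zeta$ and $\sigma_\zeta(\mathsf U):=X_{A-\zeta}$. The right side of (3.2) vanishes for $\xi+\xi'=A$. So there is a positive vector $f_\zeta$, analytic in $\zeta$, with
$$\sum_{e'}v(e,e')\sigma_\zeta(e')f_\zeta(e')=f_\zeta(e).$$
The *$\zeta$-walk* is the path whose steps form the Markov chain with transition probabilities $v(e,e')\sigma_\zeta(e')f_\zeta(e')/f_\zeta(e)$. Let $E_\zeta(k,l):=X_\zeta^kX_{A-\zeta}^{-l}$.

Fix $\xi\ne\eta$ in $(0,A)$ and put $\xi':=A-\eta$. We define a $\sigma$-finite measure $W$ on bi-infinite up-right paths. Let $\gamma$ be a finite path from $z$ to $z'$, with first step $e$ and last step $e'$. The set of paths containing $\gamma$ has measure
$$\frac{f_\xi(e)}{f_\xi(\mathsf U)}\,E_\xi(z)\cdot\mathrm{wt}(\gamma)\cdot\frac{f_\eta(e')}{f_\eta(\mathsf R)}\,\frac1{E_\eta(z')}.$$
These prescriptions are consistent by the eigenvector equation. Given a segment, the later steps are those of an $\eta$-walk. The earlier steps, read backwards, are those of a $\xi$-walk.

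Let $M:=E_\xi/E_\eta$ and $\varrho:=M(1,1)$. Then $\varrho<1$ if and only if $\xi>\eta$. The measure of the paths through a vertex $z$ is $\kappa M(z)$, where $\kappa>0$ does not depend on $z$ and is analytic in $(\xi,\eta)$. We write $\gamma+j$ for the translate of $\gamma$ by $(j,j)$, which lies below $\gamma$ when $j>0$.

**Lemma 3.1.** *Fix a vertex $z\in\mathbb Z^2$. Sample $\gamma$ from $W$ conditioned to pass through $z$, independently of the configuration. Let $J$ be the least integer such that $\gamma+J$ is weakly below $\Gamma_1$ at some time $t$ with $|t|\le N-1$. Then $\Omega_N(\xi,\xi')$ lies between*
$$M(z)\,\mathbb E\varrho^J\qquad\text{and}\qquad M(z)\,\mathbb E\varrho^{J-1}.$$
*If $\xi>\eta$, we also have $\mathbb E\max_{z'\in\Gamma_1}M(z')\le\Omega_N(\xi,\xi')$.*

*Proof.* A configuration on the enlarged grid consists of a configuration on the original grid and one more path, which enters in row $0$. If this path goes through the corner $(0,0)$, the new row and column contribute $c\,b_\xi^Nb_{\xi'}^N$.

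Otherwise the path turns up at some $(k,0)$, crosses the quadrant $Q:=\{k,l\ge1\}$, and turns up again at some $(0,l)$. The new row and column then contribute
$$b_\xi^Nb_{\xi'}^N\,\frac{c^2a_{\xi+\xi'}}{a_\xi a_{\xi'}}\,X_\xi^kX_{\xi'}^l.$$
By (3.1), the passage $\gamma$ from $(k,0)$ to $(0,l)$ multiplies the weight of the original grid by $\mathrm{wt}(\gamma)I(\gamma)$. Here $I(\gamma):=\omega^{\#\{\text{vertices shared with }\Gamma_1\}}$ if the enlarged configuration is legal, and $I(\gamma):=0$ otherwise.

The $W$-measure of this passage is exactly $X_\xi^kX_{\xi'}^l\,\mathrm{wt}(\gamma)$. Therefore
$$\Omega_N=1-\frac1P\,\mathbb E\int_{\{\gamma\text{ meets }Q\}}I\,dW,\qquad P:=-\frac{a_\xi a_{\xi'}}{c\,a_{\xi+\xi'}}.\tag{3.3}$$

Suppose that $\xi>\eta$. We compute $W(\gamma\text{ meets }Q)$ in two ways. Summing over the lengths of the straight runs of a passage gives $\frac caX_\xi X_{\xi'}$ divided by the left side of (3.2), and this equals $P$. On the other hand, a path meets $Q$ if and only if it passes through $(j,j)$ for some $j\ge1$. Hence
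$$P=\kappa\varrho/(1-\varrho).$$
By analyticity this identity also holds for $\xi<\eta$. In that case it says that the paths missing $Q$ have measure $-P$. Setting $I:=1$ for the paths that miss $Q$, we can rewrite (3.3) as
$$\Omega_N=\frac{1-\varrho}{\kappa\varrho}\,\mathbb E\int(1-I)\,dW\quad(\xi>\eta),\qquad \Omega_N=\frac{\varrho-1}{\kappa\varrho}\,\mathbb E\int I\,dW\quad(\xi<\eta).\tag{3.4}$$

Every path passes through exactly one of the points $z+(j,j)$. So $W$ is the sum over $j\in\mathbb Z$ of $\kappa M(z)\varrho^j$ times the law of $\gamma+j$.

If $j<J$, then $\gamma+j$ is strictly above $\Gamma_1$ at all times $|t|\le N-1$, so $I(\gamma+j)=1$. If $j>J$, then it is strictly below $\Gamma_1$ at one of these times, so $I(\gamma+j)=0$. Finally, $0\le I(\gamma+J)\le1$ because $\omega\le1$. Summing the geometric series in (3.4) gives the first claim.

For the second claim, let $z'\in\Gamma_1$. Every path through $z'+(j,j)$ with $j\ge1$ has $I=0$. Thus $\int(1-I)\,dW\ge\kappa M(z')\varrho/(1-\varrho)$, and we conclude by (3.4). ∎

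### 3.2. The scaling limit

Let $\mathsf B$ be a two-sided Brownian motion with $\mathsf B(0)=0$. All Brownian motions and bridges have variance $2$ per unit time. Put
$$\mathsf B_{u,v}(x):=\mathsf B(x)+2v\max(x,0)+2u\max(-x,0).$$
For $x_0\in\mathbb R$, define the sheared curves
$$\mathcal L_j^{N,x_0}(x):=\mathcal L^N_j(x_0+x)+x_0^2+2x_0x.$$

**Proposition 3.2.** *Fix $u,v,x_0\in\mathbb R$ with $u+v\ne0$, and write $\mathcal L:=\mathcal L_1^{N,x_0}$. There are numbers $\theta_N\to u+v$ and $\alpha_N\to u^2-v^2$, and random functions $\gamma^N$ independent of the configuration, with the following properties as $N\to\infty$.*

(i) *If $u+v>0$, then $\limsup\mathbb E\max_xe^{\theta_N\mathcal L(x)+\alpha_Nx}\le e^{(u^3+v^3)/3}$.*

(ii) $\mathbb E\exp\big(\theta_N\max_x(\mathcal L(x)-\gamma^N(x))\big)\to e^{(u^3+v^3)/3}$.

(iii) *$\gamma^N\to\mathsf B_{u,v}$ in distribution, uniformly on compact sets. Moreover, with $\lambda:=2+2|u|+2|v|$,*
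$$\limsup\mathbb P\big(|\gamma^N(x)|>m+\lambda|x|\text{ for some }x\big)\le4e^{-m}.$$

*Proof.* First let $x_0=0$. Take $\xi:=\xi_0+\varepsilon u$ and $\eta:=\xi_0-\varepsilon v$. We have
$$\log M(k,l)=-\int_\eta^\xi(kg_1+lg_2)\,d\zeta.$$
Let $z_0:=N(k_0,l_0)$. Expanding around $\xi_0$ and using (1.2), we find that a point with coordinates $(x,h)$ satisfies
$$M=M(z_0)\,e^{\theta_Nh+\alpha_Nx},\qquad\theta_N=u+v+O(\varepsilon),\quad\alpha_N=u^2-v^2+O(\varepsilon).\tag{3.5}$$
Since $F(A-\eta)=-F(\eta)$, Proposition 2.2 and the choice of $\varepsilon$ give
$$\frac{\Omega_N(\xi,\xi')}{M(z_0)}=(1+O(\varepsilon))\exp\Big(-N\int_\eta^\xi R\,d\zeta\Big)\longrightarrow e^{(u^3+v^3)/3}.\tag{3.6}$$

Apply Lemma 3.1 with $z$ a lattice point nearest to $z_0$, and let $\gamma^N$ be the path $\gamma$ in the coordinates (1.2). By (3.5), $\varrho\to1$ and $\varrho^J=\exp(\theta_N\max(\mathcal L-\gamma^N))$. Now (i) and (ii) follow from (3.6).

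For (iii), the steps of $\gamma$ form a two-state Markov chain whose transition matrix converges, so Donsker's theorem for Markov chains applies. To find the drift and variance, let $\eta':=\xi_0-\varepsilon(v+\beta)$. The density of the $\eta'$-walk with respect to the $\eta$-walk is a martingale. Up to a factor $1+O(\varepsilon)$, it equals $E_\eta/E_{\eta'}$ at the endpoint divided by its initial value. By (3.5), this is
$$\exp\big((\beta+o(1))h-(2v\beta+\beta^2+o(1))x\big).$$
So the drift is $2v$ and the variance is $2$. Doob's inequality with $\beta=\pm1$ gives the tail bound for $x\ge0$. The case $x\le0$ is symmetric.

For general $x_0$, use the parameters $(u+x_0,v-x_0)$ and a lattice point $z$ nearest to the point with coordinates $(x_0,-x_0^2)$. Direct substitution shows that (3.5) and (3.6) keep their form in the sheared coordinates, with this point in place of $z_0$. The same proof applies. ∎

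We record two consequences of (i). Taking $u+v=2$ and $u-v=\pm(\lambda+1)$, we get for every $\lambda>0$
$$\limsup\mathbb E\exp\max_x\big(\mathcal L_1^{N,x_0}(x)+\lambda|x|\big)\le C_\lambda,\tag{3.7}$$
with $C_\lambda$ independent of $x_0$. Taking $u=v=\theta/2>0$, we get
$$\limsup\mathbb E\,e^{\theta_N(\mathcal L_1^N(x_0)+x_0^2)}\le e^{\theta^3/12}.\tag{3.8}$$

## 4. Tightness and the Gibbs property

### 4.1. Resampling

Fix $j$ and a time interval. Condition on the paths $\Gamma_i$ with $i>j$. Condition also on $\Gamma_1,\dots,\Gamma_j$ outside the interval and on their first and last edges inside it, which we call the *boundary edges*. The remaining parts of $\Gamma_1,\dots,\Gamma_j$ are distributed according to (3.1).

We call this law the *Gibbs measure with floor* $\Gamma_{j+1}$. We also consider it with other boundary edges, with no floor, and with the floor replaced by the constraint that $\Gamma_j$ be weakly above it at one given time.

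**Lemma 4.1.** *For each of these measures, raising the boundary edges raises the paths stochastically. Removing the floor, or replacing it by the constraint at one time, lowers the paths stochastically.*

*Proof.* Write the paths as height functions $y_i(t)$, interpolated linearly. They are ordered and share no edges if and only if $y_i>y_{i+1}$ at all half-integer times. Two paths cannot cross strictly between integer times, so this condition is preserved by pointwise maxima and minima.

The weight (3.1) is a product of two kinds of factors. The first is a function of $y_i(t+1)-y_i(t-1)\in\{0,\pm2\}$, equal to $c/a$ at $0$ and to $b/a$ at $\pm2$. The second is a function of $y_i(t)-y_{i+1}(t)\in\{0,2,4,\dots\}$, equal to $\omega$ at $0$ and to $1$ elsewhere. Both are log-concave by (1.1), so the weight is log-supermodular.

The first claim is now Holley's inequality [Hol]. The second is the FKG inequality, because the factor contributed by the floor is an increasing function of $y_j$. ∎

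**Lemma 4.2.** *Suppose that, in the coordinates (1.2) or their shears, the interval converges to a nondegenerate interval and the boundary edges converge to strictly ordered values at each end. Suppose that the floor is either absent or converges uniformly to a continuous function lying strictly below these values at both ends. Then the Gibbs measure converges to the law of $j$ Brownian bridges conditioned to avoid each other and the floor.*

*Proof.* A single path with prescribed boundary edges is a $\xi_0$-walk conditioned on these edges. By the local limit theorem for finite Markov chains, on each half of the interval its law has a bounded and convergent density with respect to the unconditioned walk. By Donsker's theorem, it therefore converges to a Brownian bridge.

Relative to $j$ independent such paths, the Gibbs measure has an unnormalized density lying between the indicators of strict and weak ordering, since $\omega\le1$. For Brownian bridges these two events differ by a null set and have positive probability. ∎

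**Lemma 4.3.** *Let $I$ and $I'$ be disjoint compact intervals, with $I$ to the left of $I'$. Let $y,y'\in\mathbb R$ and $\delta>0$. Let $x_1$ be the first lattice time in $I$ at which $\mathcal L_j^{N,x_0}\ge y$, and let $x_2$ be the last lattice time in $I'$ at which $\mathcal L_j^{N,x_0}\ge y'$. Given that these times exist, and given their values, the restriction of $\mathcal L_j^{N,x_0}$ to $[x_1,x_2]$ stochastically dominates a process with the following limit, uniformly in $(x_1,x_2)$: the lowest of $j$ nonintersecting Brownian bridges from $(y-i\delta)_{i\le j}$ to $(y'-i\delta)_{i\le j}$.*

*Proof.* The values of $x_1$ and $x_2$ are determined by the paths outside $(x_1,x_2)$. So the conditional law inside this interval is a mixture of Gibbs measures. Remove the floor and lower the boundary edges using Lemma 4.1, and then apply Lemma 4.2. Uniformity follows from compactness. ∎

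### 4.2. Subsequential limits

An ordered family of continuous random curves has the *Brownian Gibbs property* if the following holds for every $j$ and every compact interval. Given everything else, the top $j$ curves on this interval are Brownian bridges conditioned to avoid each other and the $(j+1)$st curve.

**Proposition 4.4.** *The ensembles $(\mathcal L_j^N)_{j\ge1}$ are tight. Every subsequential limit $\mathcal L$ has the Brownian Gibbs property, and the random variables $\mathcal L_1(x)+x^2$, $x\in\mathbb R$, form a tight family.*

*Proof.* All probability bounds below hold in the limit superior as $N\to\infty$. Consider two statements, in which the constants do not depend on $x_0$.

- $(\mathrm H_j)$ For every $\delta>0$ there is $K$ such that $\mathbb P\big(\max_{[-K,K]}\mathcal L_j^{N,x_0}<-K\big)\le\delta$.
- $(\mathrm L_j)$ For all $\delta,K'>0$ there is $m$ such that $\mathbb P\big(\min_{[-K',K']}\mathcal L_j^{N,x_0}<-m\big)\le\delta$.

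Statement $(\mathrm H_j)$ implies $(\mathrm L_j)$. Indeed, applied at $x_0\pm(K+K'+1)$, it gives a point on each side of $[-K',K']$ where $\mathcal L_j^{N,x_0}$ is bounded below. We then apply Lemma 4.3.

*Step 1: the top curve.* Use Proposition 3.2 with $u=v=-1/2$. By (ii) and Markov's inequality, $\max(\mathcal L_1^{N,x_0}-\gamma^N)\ge-m$ with probability at least $1-e^{-m}$. By (iii) and (3.7), the bounds
$$|\gamma^N(x)|\le m+4|x|,\qquad\mathcal L_1^{N,x_0}(x)\le m-5|x|$$
hold for all $x$ with probability at least $1-Ce^{-m}$. On these events the maximum is attained at some $|x|\le3m$, and there $\mathcal L_1^{N,x_0}(x)\ge-14m$. This proves $(\mathrm H_1)$, and hence $(\mathrm L_1)$. Together with (3.8), it shows that $\mathcal L_1^N(x)+x^2$ is tight, uniformly in $x$.

*Step 2: the lower curves.* Let $j\ge2$. By Step 1, for large $K$ we have
$$\mathcal L_1^{N,x_0}(\pm K)\le-K^2/2\quad\text{and}\quad\mathcal L_1^{N,x_0}(0)\ge-K\tag{4.1}$$
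with probability at least $1-\delta$. Resample the top $j-1$ paths on $[-K,K]$. Suppose that the first inequality in (4.1) holds and that the floor $\mathcal L_j^{N,x_0}$ stays below $-m$.

Raise the boundary edges to the heights $-K^2/2+i$ for $1\le i<j$, and let $\mathbb Q$ be the Gibbs measure with these edges and no floor. By Lemma 4.1, the conditional probability of the second inequality in (4.1) is at most
$$\frac{\mathbb Q(\text{the top path is at least }-K\text{ at }0)}{\mathbb Q(\text{all paths stay above }-m)}.$$
By Lemma 4.2, the numerator is at most $K^Ce^{-K^3/C}$ in the limit, which is less than $\delta/2$ for large $K$. The denominator exceeds $1/2$ once $m$ is large in terms of $K$. So the floor stays below $-m$ with probability at most $2\delta$. This proves $(\mathrm H_j)$, and hence $(\mathrm L_j)$.

*Step 3: equicontinuity.* Fix $j$, $K$ and $\beta>0$. By $(\mathrm L_j)$ and (3.7), there is $m$ such that $|\mathcal L_j^N|\le m$ on $[-K-3,K+3]$ with probability as close to $1$ as we wish.

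Divide $[-K-1,K+1]$ into intervals of a small length $\delta$. Let $I'$ be one of them and let $y'\in\beta\mathbb Z\cap[-m-\beta,m]$. Apply Lemma 4.3 with $I=[-K-3,-K-2]$, $y=-m$ and spacing $\beta/(2j)$. The probability that the $j$ bridges avoid each other is bounded below independently of $\delta$. So the following event has probability at most $Ce^{-\beta^2/(C\delta)}$, with $C$ independent of $\delta$: the curve $\mathcal L^N_j$ is at least $-m$ on $I$, reaches $y'$ on $I'$, and drops below $y'-\beta$ on the left neighbor of $I'$. The same bound holds for the right neighbor.

There are $O(1/\delta)$ choices of $(I',y')$. So, with probability close to $1$, the maximum of $\mathcal L^N_j$ on each interval exceeds its minimum on each neighbor by at most $2\beta$. The oscillation on each pair of adjacent intervals is then at most $4\beta$. This proves tightness.

*Step 4: the Gibbs property.* Fix $j$ and $x$, and resample the top $j$ paths on $[x-1,x+1]$. We may suppose that the boundary edges and the floor lie in $[-m,m]$. Replace the floor by the constraint at time $x$, and lower the boundary edges to the heights $-m-i$ for $1\le i\le j$.

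By Lemmas 4.1 and 4.2,
$$\mathbb P\big(\mathcal L_j^N(x)-\mathcal L_{j+1}^N(x)\le\beta\ \big|\ \text{boundary edges and floor}\big)\le\sup_{|y|\le m}\mathbb P(Y\le y+\beta\mid Y\ge y)+o(1).$$
Here $Y$ is the midpoint value of the lowest of $j$ nonintersecting bridges with these boundary values. The law of $Y$ has no atoms and is unbounded above, so the supremum tends to $0$ with $\beta$.

Thus the curves of $\mathcal L$ are almost surely strictly ordered at each fixed time. We may now use the Skorokhod representation theorem and Lemma 4.2 to pass to the limit in the discrete Gibbs property. ∎

## 5. Proof of Theorem 1.2

We use two known results.

**Theorem 5.1** ([AH]). *Let $\mathcal L=(\mathcal L_j)_{j\ge1}$ have the Brownian Gibbs property on $\mathbb R$. Suppose that for every $\delta>0$ there is $K$ with*
$$\mathbb P\big(|\mathcal L_1(x)+x^2|\le\delta x^2+K\big)\ge1-\delta\quad\text{for all }x.$$
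*Then $\mathcal L$ has the law of $(\mathcal A_j(x)+\mathfrak lx+\mathfrak c)_{j,x}$ for some random pair $(\mathfrak l,\mathfrak c)$ independent of $\mathcal A$.*

**Theorem 5.2** ([BR, CFS]). *If $\mathsf B$ is independent of $\mathcal A$, then $\max_x(\mathcal A_1(x)+\mathsf B(x))$ has the Baik–Rains distribution $F_0$, whose mean is $0$.*

*Proof of Theorem 1.2.* Let $\mathcal L$ be a subsequential limit. By Proposition 4.4 and Theorem 5.1, it suffices to show that $\mathfrak l=\mathfrak c=0$.

The Tracy–Widom tail $\mathbb P(\mathcal A_1(0)>s)=\exp(-\frac43s^{3/2}+O(\log s))$, applied at $s=\theta^2/4$, gives $\mathbb Ee^{\theta\mathcal A_1(0)}\ge\theta^{-C}e^{\theta^3/12}$ for large $\theta$. By (3.8) and Fatou's lemma,
$$\mathbb E\,e^{\theta\mathcal A_1(0)}\cdot\mathbb E\,e^{\theta(\mathfrak lx+\mathfrak c)}=\mathbb E\,e^{\theta(\mathcal L_1(x)+x^2)}\le e^{\theta^3/12}.$$
Letting $\theta\to\infty$, we find that $\mathfrak lx+\mathfrak c\le0$ almost surely for each $x$. Hence $\mathfrak l=0$ and $\mathfrak c\le0$.

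For $\theta\ge0$, let
$$S_\theta:=\max_x\big(\mathcal L_1(x)-\mathsf B(x)+\theta|x|\big),$$
with $\mathsf B$ independent of $\mathcal L$. Apply Proposition 3.2 with $u=v=-\theta/2<0$. By (iii) and (3.7), the maximum in (ii) converges in distribution to $S_\theta$ along our subsequence. Fatou's lemma gives
$$\mathbb Ee^{-\theta S_\theta}\le e^{-\theta^3/12}<1.$$
The positive part of $S_\theta$ is integrable by (3.7), so Jensen's inequality gives $\mathbb ES_\theta>0$.

As $\theta\downarrow0$ we have $S_\theta\downarrow S_0$, and therefore $\mathbb ES_0\ge0$. By Theorem 5.2, $\mathbb ES_0=\mathbb E\mathfrak c$. Since $\mathfrak c\le0$, we conclude that $\mathfrak c=0$. ∎

*Proof of Corollary 1.4.* By Theorem 1.2, $\Gamma_1/N$ passes within $o(1)$ of each point of the arc, with probability tending to $1$. The paths are Lipschitz, so this holds uniformly along the arc.

The equation $R(\xi_0)=0$ gives $l_0g_2(\xi_0)\le-F'(\xi_0)$. As $\xi_0\to0$, the right side stays bounded while $g_2\to\infty$, so $l_0\to0$. Similarly, $k_0\to0$ as $\xi_0\to A$. Thus the arc joins the two sides adjacent to the corner. Since $\Gamma_1$ is monotone, it stays within $o(N)$ of these sides beyond the ends of the arc. ∎

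*Proof of Corollary 1.5.* Here $A=B=\pi/3$. At $\xi_0=\pi/6$ we compute
$$k_0=l_0=1-\tfrac{\sqrt3}2,\qquad g_1=g_2=\sqrt3,\qquad R''=-3.$$
A square block at the bottom right corner consists of zeros if and only if no path enters it. Hence $\Gamma_1$ crosses the diagonal $k=l$ at $k=m_N+1$. By (1.2),
$$\mathcal L_1^N(0)=2\sqrt3\,\big(2/(3N)\big)^{1/3}\,(Nk_0-m_N-1),$$
and $2\sqrt3\,(2/3)^{1/3}=2^{4/3}3^{1/6}$. The result follows from Theorem 1.2. ∎

## 6. Further directions

Our argument does not cover the disordered weights with $c<\max(a,b)$. We used (1.1) in the estimate (2.1), in the bound $\omega\le1$, and in Lemma 4.1. The last two uses appear to be the serious ones.

**Question 6.1.** Does Theorem 1.2 hold for all weights with $\Delta<1$?

For $\Delta<-1$, the model is also expected to have an inner boundary, surrounding an antiferroelectric region. Our results concern only the outer one.

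**Question 6.2.** Can the inner boundary be probed by a similar perturbation of the rapidities?
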